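\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}\def\PP{\mathbb P}
\def\cH{\mathcal H}\def\cX{\mathcal X}\def\cD{\mathcal D}\def\cN{\mathcal N}
\def\bu{\mathbf u}\def\bv{\mathbf v}\def\bxi{\boldsymbol\xi}
\def\e{\varepsilon}\def\la{\langle}\def\ra{\rangle}\def\pp{\mathfrak p}
\def\one{\mathbf 1}\def\Dom{\operatorname{Dom}}

\begin{document}
\title[White noise for the Benjamin-Ono equation on the line]
{Invariance and mixing of the white noise for the Benjamin-Ono equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct the flow of the Benjamin-Ono equation, posed on the real line, for almost every datum distributed according to the white noise. These data do not decay and their regularity is below the threshold of the deterministic theory. After a logarithmically divergent translation, the flow is a limit of periodic solutions, as the temperature and the period tend to infinity. It has continuous trajectories, it preserves the white noise and it is mixing of all orders.
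\end{abstract}
\maketitle

\section{Introduction, preliminaries and statement of the main results}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\R)$. We set $D\equiv-i\partial_x$, $\la x\ra\equiv(1+x^2)^{1/2}$ and $(\tau_af)(x)\equiv f(x-a)$. Distributions on $\T_\ell\equiv\R/(2\pi\ell\Z)$ are identified with periodic distributions on $\R$. The white noise is the real centered Gaussian distribution $\xi$ such that $\E|\la\xi,\varphi\ra|^2=\|\varphi\|^2$. Its law is denoted by $\mu$. Almost surely, $\xi\in H^s_{loc}(\R)$ if and only if $s<-1/2$.

We study the Benjamin-Ono equation
\begin{equation}\label{BO}
\partial_tu+\partial_x\big(|D|u+u^2\big)=0,\qquad u|_{t=0}=u_0 ,
\end{equation}
with $u$ real valued. It is Galilean invariant: if $u$ is a solution, then so is $\tau_{2ct}u+c$ for $c\in\R$. By G\'erard-Kappeler-Topalov \cite{GKT}, for $s>-1/2$ the flow of smooth solutions extends to a continuous map from $H^s(\T_\ell)$ to $C(\R;H^s(\T_\ell))$, and this fails for $s=-1/2$. Killip-Laurens-Vi\c san \cite{KLV} proved the well-posedness in $H^s(\R)$, $s>-1/2$.

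The statistical study of (\ref{BO}), in the sense of Lebowitz-Rose-Speer \cite{LRS}, started with the construction of a Gibbs measure by Tzvetkov \cite{Tz1}. Its invariance is due to Deng \cite{De}. For further invariant measures see \cite{DTV,Tz2}. All these measures live on the circle, where the solutions are almost periodic in time \cite{GK,GKT}. One must therefore pass to infinite volume in order to see a return to equilibrium. Because the cubic part of the energy is focusing, the measure of \cite{Tz1} is not expected to survive in this limit (see \cite{Ri} and the introduction of \cite{KMV}). The natural equilibrium state on the line is $\mu$, which is formally proportional to $\exp(-\frac12\int u^2)du$.

Our aim is to construct the dynamics of this state and to show that it is mixing. For $\ell\geq1$ and $0\le\e\le1$ we set
$$
\xi^{\ell,\e}\equiv\frac1{\sqrt{2\pi\ell}}\sum_{n\neq0}\frac{g_n\,e^{inx/\ell}}{\sqrt{1+\e|n|/\ell}},\qquad
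g_n\equiv\frac1{\sqrt{2\pi\ell}}\int_{-\pi\ell}^{\pi\ell}e^{-inx/\ell}\xi(x)dx .
$$
For $\e>0$ this is the Gaussian field underlying the Gibbs measure of $\T_\ell$ at temperature $1/\e$. It belongs to all Sobolev spaces of negative index, so it generates a global solution $u^{\ell,\e}$ of (\ref{BO}). We fix from now on a number $s<-1/2$ and we set
$$
c_\e\equiv\frac1{2\pi}\log\frac1\e\,.
$$

\begin{theorem}\label{thm1}
There are Borel maps $\Phi(t)$, $t\in\R$, each defined $\mu$ almost everywhere, with the following properties.
\begin{itemize}
\item[(i)] For every $t$, with both limits taken in probability in $H^s_{loc}(\R)$,
$$
\Phi(t)\xi=\lim_{\ell\to\infty}\ \lim_{\e\to0}\ u^{\ell,\e}(t,\cdot-2c_\e t).
$$
\item[(ii)] Each $\Phi(t)$ preserves $\mu$ and commutes with translations. Moreover $\Phi(0)={\rm Id}$ and, for all $t,t'$, one has $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ almost everywhere.
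\item[(iii)] The process $t\mapsto\Phi(t)\xi$ has a version whose trajectories belong to $C(\R;H^s_{loc}(\R))$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
The flow is mixing of all orders in space and time. Namely, for $k\geq2$ and $F_1,\dots,F_k\in L^\infty(d\mu)$,
$$
\int\prod_{j=1}^kF_j\big(\tau_{x_j}\Phi(t_j)u\big)d\mu(u)\longrightarrow\prod_{j=1}^k\int F_j\,d\mu
$$
as $\min_{i\neq j}(|t_i-t_j|+|x_i-x_j|)\to\infty$.
\end{theorem}

Thus, although (\ref{BO}) is integrable, every measurable conserved quantity is $\mu$ almost surely constant. If the law of $u_0$ is absolutely continuous with respect to $\mu$, for instance if $u_0=\xi+v$ with a fixed real $v\in L^2(\R)$, then the law of $\Phi(t)u_0$ converges to $\mu$ on every Borel set as $t\to\pm\infty$. White noises of any variance and mean are covered by scaling and Galilean invariance.

The closest results concern the KdV equation. Killip-Murphy-Vi\c san \cite{KMV} constructed its white noise flow on the line and conjectured that it is mixing. A proof of this conjecture is given in the recent preprint \cite{KdV}. Earlier works in infinite volume include \cite{Bo} and McKean's ergodic theorem for the sinh-Gordon equation \cite{McK}. For KdV the white noise is subcritical, and \cite{KMV} relies on the exponential decay of a Green function. For (\ref{BO}) the noise is too rough even for the local theory, and the Lax operator is nonlocal, with a kernel decaying like $1/|x-y|$. The inner limit in (i) concerns the circle, where the problem was raised and a divergent renormalization was predicted in \cite{Tz2}. Here it is an intermediate step.

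Our approach starts from the identity behind G\'erard's explicit formula \cite{Ge}. If $L$ is the Lax operator and $X$ the multiplication by $x$, then the flow changes the pair $(X,L)$ into $(X+2tL,L)$, up to a unitary equivalence. We take this as the definition of a solution. We show that it is stable under limits and that it determines $u(t)$, which characterizes $\Phi(t)$ without reference to an approximation. We define $L$ by the paracontrolled calculus of \cite{GIP}, as was done in \cite{AC} for the Anderson Hamiltonian. Its self-adjointness is proved by an argument of Pastur's type \cite{Pa}. The idea of reaching the white noise through Gibbs measures of high temperature is due to Oh-Quastel-Valk\'o \cite{OQV}.

The mixing comes from the Galilean invariance. Adding $a/(2t)$ to the datum on an interval of length $t^{3/2}$ hardly changes its law, but it translates the solution at time $t$ by $a$. This is in the spirit of Mermin-Wagner \cite{MW} and of Marcus' shearing argument for horocycle flows \cite{Ma}, and we claim no priority for the mechanism.

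We do not obtain a rate of mixing. Nor do we prove (i) for arbitrary regularizations of $\xi$; Corollary~\ref{conv} gives a sufficient condition.

The paper proceeds as follows. Section~2 contains the product estimates and Section~3 the construction of $L$. In Section~4 we study the operator form of (\ref{BO}). Theorems~\ref{thm1} and \ref{thm2} are proved in Sections~5 and 6.

\section{Elementary paraproduct inequalities}

Fix $0<\delta\leq1/100$ such that $s<-\frac12-2\delta$, and set
$$
\beta\equiv\tfrac12-\delta,\qquad\gamma\equiv0.95,\qquad\gamma_0\equiv\tfrac35\gamma=0.57 .
$$
Let $\chi$ be real, smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $S_k\equiv\chi(2^{-k}D)$ for $k\geq0$, $S_k\equiv0$ for $k<0$, and
$$
\Delta_k\equiv S_k-S_{k-1},\qquad\tilde\Delta_k\equiv\sum_{|j-k|\leq2}\Delta_j,\qquad f\prec u\equiv\sum_jS_{j-3}f\,\Delta_ju .
$$
Then $fu=f\prec u+u\prec f+\sum_k\Delta_kf\,\tilde\Delta_ku$. We use the weighted norms
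$$
|f|_a\equiv\|\la x\ra^{-a}f\|,\qquad\|f\|_{\sigma,a}\equiv\sup_k2^{\sigma k}|\Delta_kf|_a .
$$
The Bernstein inequalities hold in $|\cdot|_a$ for every $a$. The projector $\Pi\equiv\one_{[0,\infty)}(D)$ is bounded in $|\cdot|_a$ for $|a|<1/2$. For $0<\sigma<1$,
\begin{equation}\label{incr}
|\tau_yf-f|_a\leq C|y|^\sigma\la y\ra^{|a|}\|f\|_{\sigma,a}.
\end{equation}
Given $u$, we set $w_0\equiv0$ and
$$
w_k=w_k(u)\equiv-D^{-1}\Pi\Delta_ku\quad(k\geq1),\qquad w=w(u)\equiv\sum_kw_k,\qquad w\circ v\equiv\sum_kw_k\tilde\Delta_kv .
$$
For the white noise $w\circ u$ diverges, so we treat it as an additional datum. Let $\Lambda(x)\equiv(\log(3+x^2))^{2/3}$. For a pair $\bu=(u,Z)$ we define
$$
\|Z\|_*\equiv\sup_k2^{-2\delta k}\|\Lambda^{-2}\Delta_kZ\|_{L^\infty},\qquad
\|\bu\|_{\cX}\equiv\sup_k2^{-(\frac12+\delta)k}\|\Lambda^{-1}\Delta_ku\|_{L^\infty}+\|Z\|_* .
$$
If $c\in\R$ and $u$ is real and bounded with all its derivatives, we say that the pair
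$$
J(u,c)\equiv(u,\ w(u)\circ u+c)
$$
is smooth. Let $\cX$ be the closure of the set of smooth pairs. It is a Polish space, on which translations act continuously. For $u$ on $\T_\ell$ we have $\|w_k\tilde\Delta_ku\|_{L^1}\leq C2^{-2\beta k}\|u\|_{H^{-\delta}}^2$, and similarly for the associated bilinear expression. By the Bernstein inequality, $J$ therefore extends to a continuous map from $H^{-\delta}(\T_\ell;\R)\times\R$ to $\cX$.

Given $\bu\in\cX$ and a function $f$, we set
$$
r_k\equiv\Delta_kf-fw_k,\qquad[f]_{\sigma,a}\equiv|f|_a+\sup_k2^{\sigma k}|r_k|_a ,
$$
and we define the renormalized product
\begin{equation}\label{prod}
\bu\diamond f\equiv f\prec u+u\prec f+fZ+\sum_kr_k\tilde\Delta_ku .
\end{equation}
For a smooth pair, $J(u,c)\diamond f=(u+c)f$.

\begin{lemma}\label{para}
Let $a<a'$ and $Z_n\equiv Z-w\circ S_nu$. There is $C$, bounded by a polynomial in $\|\bu\|_{\cX}$, such that for $k,n\geq1$,
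\begin{align}
\|f\|_{\beta,a'}+\|\bu\diamond f\|_{-1,a'}&\leq C[f]_{\gamma_0,a},\label{p1}\\
|D^{-1}\Pi\Delta_k(\bu\diamond f)+fw_k|_{a'}&\leq C2^{-2\beta k}[f]_{\gamma_0,a},\label{p2}\\
\|\bu\diamond f-(S_nu+Z_n)f\|_{-1,a'}&\leq C2^{-\delta n}[f]_{\gamma_0,a}.\label{p3}
\end{align}
\end{lemma}
\begin{proof}
Each factor $\Lambda$ is absorbed by an arbitrarily small increase of $a$. Since $|w_k|\leq C2^{-\beta k}\Lambda$, the identity $\Delta_kf=fw_k+r_k$ gives the bound for $\|f\|_{\beta,a'}$. Next we use H\"older's inequality on dyadic blocks. The first term of (\ref{prod}) has regularity $-\frac12-\delta$. The second one has regularity $\beta-\frac12-\delta=-2\delta$, and so does the third one, because $\beta>2\delta$. The last series converges in $|\cdot|_{a'}$ because $\gamma_0>\frac12+\delta$. This proves (\ref{p1}).

The last three terms thus contribute $O(2^{-(1-2\delta)k})$ to (\ref{p2}). The kernel of $D^{-1}\Pi\Delta_k$ is $K(2^ky)$ for a Schwartz function $K$, and
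$$
D^{-1}\Pi\Delta_k(f\prec u)+fw_k=\sum_{|j-k|\leq3}\int K(2^ky)\big(S_{j-3}f(x-y)-f(x)\big)\Delta_ju(x-y)dy .
$$
By (\ref{incr}), this is $O(2^{-k}2^{-\beta k}2^{(\frac12+\delta)k})$, which gives (\ref{p2}).

Finally, the difference in (\ref{p3}) equals $f\prec u'+u'\prec f+\sum r_k\tilde\Delta_ku'$, where $u'=u-S_nu$. We have $|\Delta_ku'|\leq C2^{-\delta n}2^{(\frac12+2\delta)k}\Lambda$ and $\gamma_0>\frac12+2\delta$, so the first argument applies again.
\end{proof}

\begin{lemma}\label{lim}
Let $\bu_n\to\bu$ in $\cX$ and $f_n\to f$ as distributions. Suppose that $[f_n]_{\gamma,a}$, computed with $\bu_n$, is bounded. Then $[f]_{\gamma,a}<\infty$ and, for $a'>a$,
$$
\|f_n-f\|_{2/5,a'}+\|\bu_n\diamond f_n-\bu\diamond f\|_{-1,a'}\longrightarrow0 .
$$
\end{lemma}
\begin{proof}
The first convergence follows from (\ref{p1}) and Rellich's theorem. It implies the convergence of each $r_k$ and, by the bilinear estimates above, of the first three terms of (\ref{prod}). The last term converges by domination.
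\end{proof}

\section{Self-adjointness of the renormalized Lax operator}

Let $\cH\equiv\Pi L^2(\R)$ and $T_uf\equiv\Pi(uf)$. For $\bu\in\cX$ we set
$$
L_\bu f\equiv Df+\Pi(\bu\diamond f),\qquad\Dom L_\bu\equiv\{f\in\cH:\ [f]_{\gamma,1/4}<\infty,\ L_\bu f\in L^2\},
$$
and $\|f\|_\bu\equiv\|f\|+\|L_\bu f\|$. For a smooth pair $J(u,c)$ this is the self-adjoint operator $D+T_u+c$ with domain $\cH\cap H^1$. By (\ref{p2}), for $k\geq1$ and $a<a'$,
\begin{equation}\label{ell0}
|D^{-1}\Delta_kL_\bu f-r_k|_{a'}\leq C2^{-2\beta k}[f]_{\gamma_0,a}.
\end{equation}

\begin{lemma}\label{ell}
For $f\in\Dom L_\bu$, with $C$ polynomial in $\|\bu\|_{\cX}$,
\begin{align}
[f]_{\gamma,1/4}&\leq C\|f\|_\bu,\label{e1}\\
\|\bu\diamond f\|_{-1,1/3}&\leq C\|f\|_\bu^{3/5}\|f\|^{2/5},\label{e2}\\
\|f\|_{0.35,\,1/3}&\leq C\|f\|_\bu^{3/8}\|f\|^{5/8}.\label{e3}
\end{align}
\end{lemma}
\begin{proof}
We have $|r_k|_{1/8}\leq C\|f\|$. Hence, by H\"older's inequality,
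$$
[f]_{\gamma_0,1/5}\leq C[f]_{\gamma,1/4}^{3/5}\|f\|^{2/5}.
$$
Since $\gamma<2\beta$, (\ref{ell0}) gives $[f]_{\gamma,1/4}\leq C\|f\|_\bu+C[f]_{\gamma_0,1/5}$. Young's inequality yields (\ref{e1}), and then (\ref{e2}) follows from (\ref{p1}). For (\ref{e3}), we interpolate the two bounds on $r_k$ with the exponent $3/8$ and note that $\frac38\gamma>0.35$.
\end{proof}

\begin{lemma}\label{mult}
Let ${\rm Im}\,z<0$, $\phi(x)=(x-z)^{-1}$ and $f\in\Dom L_\bu$. Then $\phi f\in\Dom L_\bu$, $[\phi f]_{\gamma,-3/4}<\infty$ and
\begin{equation}\label{comm}
L_\bu(\phi f)=\phi L_\bu f+(D\phi)f-\frac{1}{2\pi i}\la\bu\diamond f,\bar\phi\ra\,\phi .
\end{equation}
\end{lemma}
\begin{proof}
The remainder associated to $\phi f$ is $\phi r_k+[\Delta_k,\phi]f$, and the commutator is $O(2^{-k})$ in $|\cdot|_{-1}$. By (\ref{p3}), $\bu\diamond(\phi f)=\phi(\bu\diamond f)$. For a Schwartz function $G$, the Cauchy formula gives $\Pi(\phi G)=\phi\Pi G-(2\pi i)^{-1}\la G,\bar\phi\ra\phi$. By approximation this remains true when $\|G\|_{-1,1/3}<\infty$.
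\end{proof}

\begin{lemma}\label{sym}
If $f,g\in\Dom L_\bu$ and $[f]_{\gamma,-3/4}+[g]_{\gamma,-3/4}<\infty$, then $\la L_\bu f,g\ra=\la f,L_\bu g\ra$.
\end{lemma}
\begin{proof}
We use a variant of Tao's gauge transform \cite{Tao}. Take smooth pairs $\bu_n\to\bu$. Set $v_n\equiv w(u_n)-w(u)$ and $d\equiv v_n(x-y)-v_n(x)$. Then $|v_n|\leq o(1)\Lambda$ and $|d|\leq C|y|^\beta\Lambda(x)\Lambda(y)$. In particular $e^{|v_n|}\leq C_\eta\la x\ra^\eta$ for all $\eta>0$.

Hence $f_n\equiv e^{v_n}f\to f$ in $L^2$. Expanding the exponential shows that $f_n\in\cH$, since $v_n$ has positive frequencies. If $k\geq2$ and $K_k$ is the kernel of $\Delta_k$, then $\Delta_kf_n-f_nw_k(u_n)$ equals
$$
e^{v_n}\Big(r_k+\int K_k(y)\big[(e^d-1)(f(x-y)-f(x))+(e^d-1-d)f(x)\big]dy\Big).
$$
By (\ref{incr}), the integral is $O(2^{-2\beta k})$ in $|\cdot|_{-2/3}$. Therefore $[f_n]_{\gamma,-1/2}$, computed with $\bu_n$, is bounded. By (\ref{ell0}) and Lemma~\ref{lim}, $L_{\bu_n}f_n\to L_\bu f$ weakly in $H^{-1/4}$ and $f_n\to f$ strongly in $H^{1/4}$. The same holds for $g_n\equiv e^{v_n}g$.

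As $\bu_n$ is smooth, $f_n$ and $g_n$ belong to $H^{3/4}$. Thus $\la L_{\bu_n}f_n,g_n\ra=\la f_n,L_{\bu_n}g_n\ra$, and we let $n\to\infty$.
\end{proof}

Let $\cX_r$ be the set of $\bu\in\cX$ such that $L_\bu+i$ and $L_\bu-i$ are injective.

\begin{proposition}\label{sa}
For $\bu\in\cX_r$ the operator $L_\bu$ is self-adjoint, and $\bu\mapsto(L_\bu+i)^{-1}$ is strongly continuous on $\cX_r$. The set $\cX_r$ is Borel. It has full measure for every translation invariant probability measure on $\cX$.
\end{proposition}
\begin{proof}
Lemmas~\ref{lim} and \ref{ell} give the following fact. Suppose that $\bu_n\to\bu$, that $\|f_n\|_{\bu_n}$ is bounded and that $f_n\rightharpoonup f$ in $\cH$. Then
\begin{equation}\label{weak}
f\in\Dom L_\bu,\qquad L_{\bu_n}f_n\rightharpoonup L_\bu f,\qquad f_n\to f\ \text{ in }L^2_{loc}.
\end{equation}
Let $\bu\in\cX_r$ and take smooth $\bu_n\to\bu$. By (\ref{weak}), the operators $L_\bu\pm i$ are onto, and their inverses are the weak limits of $(L_{\bu_n}\pm i)^{-1}$. These inverses are thus adjoint to each other, and $L_\bu$ is self-adjoint. The same argument now gives the weak continuity of the resolvent on $\cX_r$. For resolvents of self-adjoint operators this implies the strong continuity.

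Next let $\bu\in\cX$ be arbitrary and $f,g\in\ker(L_\bu-i)$. We apply Lemma~\ref{sym} to $\phi_Rf$ and $\phi_Rg$, where $\phi_R=iR/(x+iR)$. By (\ref{comm}), there is a linear form $b_R$ such that
$$
2i\la\phi_Rf,\phi_Rg\ra+O(1/R)=\la\phi_Rf,\phi_R\ra\overline{b_R(g)}-b_R(f)\la\phi_R,\phi_Rg\ra .
$$
Letting $R\to\infty$, we see that the scalar product of $\ker(L_\bu-i)$ is a pointwise limit of forms of rank at most $2$. Hence $\dim\ker(L_\bu-i)\leq2$. Set
$$
m_j(\bu)\equiv\sup\Big\{\int_j^{j+1}|f|^2:\ f\in\ker(L_\bu-i),\ \|f\|\leq1\Big\}.
$$
By (\ref{weak}), $m_j$ is upper semicontinuous. The bound on the dimension gives $\sum_{j\in\Z}m_j\leq2$. Under a translation invariant measure all the $m_j$ have the same mean, so they vanish almost surely. The same argument applies to $L_\bu+i$.
\end{proof}

We now single out the pairs whose second component is determined by the first one. Set
$$
\alpha_n\equiv\frac1{2\pi}\int_1^\infty\chi(2^{-n}\eta)\frac{d\eta}\eta,\qquad
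\cN(\bu)\equiv\|\bu\|_{\cX}+\sup_{n\geq1}2^{\delta n/2}\|Z-w\circ S_nu-\alpha_n\|_* .
$$
Our phase space is the translation invariant Borel set
$$
\cX_0\equiv\{\bu\in\cX_r:\ \cN(\bu)<\infty\}.
$$
The map $\bu\mapsto u$ is injective on $\cX_0$. By the Lusin-Souslin theorem, it identifies $\cX_0$ with a Borel set of distributions.

\section{An operator form of the Benjamin-Ono equation}

Let $X$ be the multiplication by $x$, with domain $\{f\in\cH:xf\in L^2\}$. The multiplication $Y$ by $(x+i)^{-1}$ is the inverse of $X+i$. Hence $X$ is maximal symmetric, and the image under $Y$ of a dense subspace is a core for $X$. By Lemma~\ref{mult}, for $\bu\in\cX_r$ the space
$$
\cD_\bu\equiv\Dom X\cap\Dom L_\bu
$$
contains $Y\Dom L_\bu$, so it is a core for $X$.

Let $\Gamma_t$ be the set of $(\bu,\bv)\in\cX_r^2$ for which there is a unitary operator $U$ on $\cH$ such that $UL_\bu U^*=L_\bv$ and, for all $f\in\cD_\bu$,
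\begin{equation}\label{rel}
Uf\in\Dom X,\qquad XUf=U(X+2tL_\bu)f .
\end{equation}

\begin{lemma}\label{core}
It suffices to check (\ref{rel}) on a subspace $\mathcal C\subset\cD_\bu$ which is a core for $X$. If $(\bu,\bv)\in\Gamma_t$, then $U\cD_\bu=\cD_\bv$, $(\bv,\bu)\in\Gamma_{-t}$ with the operator $U^*$, and $(\tau_a\bu,\tau_a\bv)\in\Gamma_t$. If also $(\bv,\bv')\in\Gamma_{t'}$, then $(\bu,\bv')\in\Gamma_{t+t'}$.
\end{lemma}
\begin{proof}
The operator $X-2tL_\bv$ is symmetric on $\cD_\bv$ and agrees with $UXU^*$ on $U\mathcal C$. Its closure extends the maximal symmetric operator $UXU^*$, so they are equal. This means that $U^*$ satisfies (\ref{rel}) on $\cD_\bv$, with $-t$ and $\bv$ in place of $t$ and $\bu$. Repeating the argument with $U^*$ gives (\ref{rel}) on $\cD_\bu$. For the remaining claims we compose the unitary operators and use $X\tau_a=\tau_a(X+a)$.
\end{proof}

The next lemma adapts the computation of \cite{Ge} to periodic potentials on the line.

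\begin{lemma}\label{smooth}
Let $u$ be a smooth periodic solution of (\ref{BO}) with zero mean and let $c\in\R$. Then $\big(J(u(0),c),J(\tau_{2ct}u(t),c)\big)\in\Gamma_t$.
\end{lemma}
\begin{proof}
Since $X\tau_{2ct}=\tau_{2ct}(X+2ct)$, we may take $c=0$. Split $u=u_++u_-$ into positive and negative frequencies. Set $L=D+T_u$ and $B_0=i(T_{|D|u}+T_u^2)$. As $i|D|u=u_+'-u_-'$, we have
$$
[B_0,L]=-T_{|D|u'}-2T_{u_-'}T_u-2T_uT_{u_+'}=-T_{|D|u'+2uu'}=\partial_tL .
$$
The operator $B_0$ is skew-adjoint and bounded on each $\cH\cap H^k$. Let $U_0(t)$ be its propagator and $U(t)\equiv U_0(t)e^{-itL(0)^2}$. Then $UL(0)U^*=L(t)$. Moreover $U$ preserves $\cH\cap H^\infty$, and on this space $\partial_tU=BU$, where
$$
B=B_0-iL^2=-i(D^2+2u_+D+2DT_{u_-}).
$$
Let $E_\eta$ be the multiplication by $e^{i\eta x}$, $\eta>0$. A direct computation gives
$$
(E_\eta B-BE_\eta)f=iE_\eta(2\eta L+\eta^2)f+2iD\one_{[0,\eta]}(D)E_\eta(u_-f).
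$$
The norm of the last term is at most $2\eta\|\one_{[-\eta,0]}(D)(u_-f)\|=o(\eta)$. We integrate $\partial_t(U^*E_\eta U)$ in time. By dominated convergence, for $f\in\cH\cap H^\infty$,
$$
U^*\frac{E_\eta-1}{i\eta}Uf-\frac{E_\eta-1}{i\eta}f\longrightarrow2tL(0)f\qquad(\eta\to0).
$$
This is (\ref{rel}) on the core $Y(\cH\cap H^\infty)$.
\end{proof}

\begin{lemma}\label{closed}
Let $\bu_n\to\bu$ and $\bv_n\to\bv$, all these pairs being in $\cX_r$. Let $U_n$ be unitary operators mapping $\Dom L_{\bu_n}$ onto $\Dom L_{\bv_n}$ and $\cD_{\bu_n}$ onto $\cD_{\bv_n}$. Suppose that, on these domains and with $\eta_n\to0$,
\begin{align*}
\|L_{\bv_n}U_nf-U_nL_{\bu_n}f\|&\leq\eta_n\|f\|,\\
\|XU_nf-U_n(X+2tL_{\bu_n})f\|&\leq\eta_n(\|Xf\|+\|f\|_{\bu_n}).
\end{align*}
Then $(\bu,\bv)\in\Gamma_t$. In particular, the closure $\overline\Gamma_t$ of $\Gamma_t$ in $\cX^2$ satisfies $\overline\Gamma_t\cap\cX_r^2=\Gamma_t$.
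\end{lemma}
\begin{proof}
We may suppose that $U_n$ converges weakly to some $U$. For $h\in\cH$, set $f_n=Y(L_{\bu_n}+i)^{-1}h$ and $f=Y(L_\bu+i)^{-1}h$. By Proposition~\ref{sa}, (\ref{comm}) and Lemma~\ref{lim},
$$
f_n\to f,\qquad Xf_n\to Xf,\qquad L_{\bu_n}f_n\to L_\bu f\qquad\text{in }\cH .
$$
Hence $\|XU_nf_n\|+\|U_nf_n\|_{\bv_n}$ is bounded. By (\ref{e3}), the sequence $(U_nf_n)$ is relatively compact in $\cH$, and so $U_nf\to Uf$ in norm. These $f$ are dense, thus $U_n\to U$ strongly.

For large $n$ the hypotheses also bound $\|Xf\|+\|f\|_{\bu_n}$ by $C(\|XU_nf\|+\|U_nf\|_{\bv_n})$ on $\cD_{\bu_n}$. The same argument then shows that $U_n^*\to U^*$ strongly. Therefore $U$ is unitary and intertwines the resolvents of $L_\bu$ and $L_\bv$. Since $X$ is closed, (\ref{rel}) holds on the core $Y\Dom L_\bu$.
\end{proof}

The main point of this section is that the operators determine the solution.

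\begin{proposition}\label{stab}
There are $\theta>0$, $C>0$ and a Schwartz seminorm $\pp$ such that, if $|t|\leq1$ and $(\bu,\bv)\in\Gamma_t\cap\cX_0^2$, then for every Schwartz function $\varphi$,
$$
|\la u-v,\varphi\ra|\leq C\big(1+\cN(\bu)+\cN(\bv)\big)^C\,|t|^\theta\,\pp(\varphi).
$$
\end{proposition}
\begin{proof}
Fix $\eta\in(0,1]$ with $\eta\geq|t|$. Below, $C$ is polynomial in $\cN(\bu)+\cN(\bv)$, and $C_m$ is also polynomial in $m$. The exponent $\theta>0$ and the seminorm $\pp$ may change from line to line.

Set $\Theta\equiv1-2iY=(x-i)/(x+i)$. The functions $e_m\equiv\pi^{-1/2}\Theta^m(x+i)^{-1}$, $m\geq0$, form an orthonormal basis of $\cH$, in which $\Theta$ is the shift.

{\bf Step 1: approximation of $e_m$.} By (\ref{e2}),
$$
|\la L_\bu f,e_m\ra|\leq C_m\|f\|_\bu^{3/5}\|f\|^{2/5}.
$$
Let $\kappa\geq1$ and $g=\one_{(\kappa,2\kappa]}(|L_\bu|)e_m$. Taking $f=L_\bu^{-1}g$, we get $\|g\|\leq C_m\kappa^{-2/5}$. We sum over dyadic intervals and use (\ref{e3}). For $e_m^\kappa\equiv\one_{[0,\kappa]}(|L_\bu|)e_m$ this gives
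\begin{equation}\label{app}
\begin{gathered}
\|e_m-e_m^\kappa\|\leq C_m\kappa^{-2/5},\qquad\|e_m^\kappa\|_\bu\leq C_m\kappa^{3/5},\\
\|e_m-e_m^\kappa\|_{0.35,\,1/3}\leq C_m\kappa^{-1/40}.
\end{gathered}
\end{equation}
Since $\|Ug\|_\bv=\|g\|_\bu$, the same summation gives $\|Ue_0\|_{0.35,\,1/3}\leq C$.

{\bf Step 2: $U$ is close to a scalar.} We first claim that for $g\in\cH$,
\begin{equation}\label{cpt}
\|g\|_{0.35,\,1/3}\leq C\ \text{ and }\ |\la g,e_m\ra|\leq C_m\eta^\theta\ \ \forall m\quad\Longrightarrow\quad\|Y^3g\|\leq C\eta^{\theta'}
\end{equation}
with some $\theta'>0$. Indeed $(1+x^2)D\Theta^m=2m\Theta^m$, and hence
$$
2m\la Y^2h,e_m\ra=\la(x-i)D(Yh),e_m\ra .
$$
Thus $\sum\la m\ra^{2\sigma}|\la Y^2h,e_m\ra|^2\leq C\|h\|_{H^\sigma}^2$ for $\sigma=0,1$, and by interpolation for $\sigma=1/4$. With $h=Yg$, the coefficients of index $m>M$ contribute at most $CM^{-1/2}$ to $\|Y^3g\|^2$. The others contribute at most $C_M\eta^{2\theta}$, because $Y^3$ is a polynomial in $\Theta$. A suitable choice of $M$ proves (\ref{cpt}).

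Multiplying $U$ by a phase, we may suppose that $c\equiv\la Ue_0,e_0\ra\geq0$. By (\ref{rel}), $UY-YU=2tYUL_\bu Y$ on $\Dom L_\bu$. So (\ref{comm}) and (\ref{e2}) give $\|(U\Theta-\Theta U)f\|\leq C\eta\|f\|_\bu$. We use (\ref{app}) with $\kappa=1/\eta$, and we argue in the same way for $U^*$. By induction on $m$,
\begin{equation}\label{shift}
\|Ue_m-\Theta^mUe_0\|+\|U^*e_m-\Theta^mU^*e_0\|\leq C_m\eta^{2/5}.
\end{equation}
As $e_0$ is orthogonal to $\Theta\cH$, we deduce that $|\la Ue_0-ce_0,e_m\ra|\leq C_m\eta^{2/5}$ for all $m$. Then (\ref{cpt}) yields $\|Y^3Ue_0-cY^3e_0\|\leq C\eta^\theta$. On the other hand, (\ref{shift}) yields $\|Y^3Ue_0-UY^3e_0\|\leq C\eta^{2/5}$. Comparing norms, we find $1-c\leq C\eta^\theta$.

Since $\|U^*e_0-e_0\|^2=2-2c$, (\ref{shift}) now gives $\|U^*e_m-e_m\|\leq C_m\eta^\theta$. The coefficients of a Schwartz function decay rapidly in $m$. Using this, and (\ref{cpt}) once more, we obtain $\theta_1>0$ such that
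\begin{equation}\label{near}
\|U^*\psi-\psi\|\leq C\eta^{\theta_1}\pp(\psi),\qquad|Uf-f|_3\leq C\eta^{\theta_1}\|f\|_\bu
\end{equation}
for all Schwartz functions $\psi\in\cH$ and all $f\in\Dom L_\bu$.

{\bf Step 3: regularity of $q\equiv u-v$.} Choose $n\geq1$ with $2^{-2n}$ comparable to $\eta^{\theta_1}$. Let $f\in\Dom L_\bu$ and $f'=Uf$, and let $r_k'$ be the remainders of $f'$ relative to $\bv$. Then
$$
fw_k(q)=\Delta_k(f-f')-(f-f')w_k(v)-r_k+r_k' .
$$
By (\ref{e1}) and (\ref{near}), $|fw_k(q)|_4\leq C2^{-\gamma k}\|f\|_\bu$ for $k\leq n+2$. Take $f=e_0^\kappa$ with $\kappa=2^{0.46k}$. By (\ref{app}),
$$
|e_0w_k(q)|_4\leq C\big(\kappa^{-2/5}2^{-\beta k}+\kappa^{3/5}2^{-\gamma k}\big)\leq C2^{-2k/3}.
$$
Since $\Delta_kq=-2\,{\rm Re}\,Dw_k(q)$ for $k\geq1$, we obtain
\begin{equation}\label{qreg}
\|S_nq\|_{-1/3,\,5}\leq C .
\end{equation}

{\bf Step 4: conclusion.} Let $\psi\in\cH$ be a Schwartz function. By (\ref{p3}) and the definition of $\cN$,
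$$
\big|\la L_\bu f,\psi\ra-\la f,(D+S_nu+\alpha_n)\psi\ra\big|\leq C2^{-\delta n/2}\|f\|_\bu\,\pp(\psi).
$$
The same holds for $\bv$ and $f'$, with the same constant $\alpha_n$. Moreover $\la L_\bv f',\psi\ra=\la L_\bu f,U^*\psi\ra$. We subtract and use (\ref{near}), together with $2^n\eta^{\theta_1}\leq C2^{-n}$. This gives
$$
|\la fS_nq,\psi\ra|\leq C2^{-\delta n/2}\|f\|_\bu\,\pp(\psi).
$$
Take again $f=e_0^\kappa$. Since $0.35>1/3$, (\ref{app}) and (\ref{qreg}) imply
$$
|\la e_0S_nq,\psi\ra|\leq C\big(2^{-\delta n/2}\kappa^{3/5}+\kappa^{-1/40}\big)\pp(\psi).
$$
Replacing $S_nq$ by $q$ costs $C2^{-n}\pp(\psi)$. With $\kappa=2^{\delta n/2}$, we get $|\la e_0q,\psi\ra|\leq C\eta^\theta\pp(\psi)$.

Now fix a Schwartz function $\rho\in\cH$ with $\rho(0)=1$ and take $\psi=\rho(x/R)e_m$, $R\geq1$. Then $\pp(\psi)$ is bounded by a polynomial in $R$ and $m$, while $|\la e_0q,e_m-\psi\ra|\leq C_mR^{-1/2}$. If $R$ is a small power of $1/\eta$, we arrive at
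$$
|\la q,(1+x^2)^{-1}\Theta^m\ra|\leq C_m\eta^\theta .
$$
As $q$ is real, the same bound holds for $\Theta^{-m}$. Finally, $(1+x^2)\varphi$ is a Fourier series in $\Theta$ with rapidly decaying coefficients. We sum over $m\in\Z$ and let $\eta$ decrease to $|t|$.
\end{proof}

In particular $\Gamma_0\cap\cX_0^2$ is the diagonal. By Lemmas~\ref{core} and \ref{closed}, $\Gamma_t\cap\cX_0^2$ is a Borel graph. It therefore defines a Borel map on a Borel subset of $\cX_0$. {\it This map is $\Phi(t)$.} It commutes with translations, and $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ wherever the right hand side is defined.

\begin{corollary}\label{conv}
Let $(\bu_n,\bv_n)$ be random variables with values in $\overline\Gamma_t$. Suppose that $\bu_n\to\bu$ in probability, with $\bu\in\cX_0$ almost surely. Suppose also that $(\bv_n)$ is tight and that its limit laws are carried by $\cX_0$. Then $\Phi(t)\bu$ is almost surely defined, and $\bv_n\to\Phi(t)\bu$ in probability.
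\end{corollary}
\begin{proof}
The argument is close to that of \cite{GyK}. Each limit law of $(\bu_n,\bv_n)$ is carried by $\overline\Gamma_t\cap\cX_0^2$, which is the graph of $\Phi(t)$. Hence $(\bu,\bv_n)\to(\bu,\Phi(t)\bu)$ in law. Let $\eta>0$. By the theorems of Lusin and Dugundji, there is a continuous map $\Psi$ from $\cX$ to the ambient normed space with $\PP(\Psi\bu\neq\Phi(t)\bu)\leq\eta$. Then $\limsup\E\min(1,\|\bv_n-\Psi\bu\|_{\cX})\leq\eta$, and the claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

We use freely the Wiener chaos bound $\|F\|_{L^p}\leq C_mp^{m/2}\|F\|_{L^1}$, valid for polynomials of degree $m$ in Gaussian variables. We write $\xi^\ell\equiv\xi^{\ell,0}$ and $\xi^\infty\equiv\xi$.

\begin{lemma}\label{lift}
For $1\leq\ell\leq\infty$, $\xi^\ell$ is almost surely the first component of a pair $\bxi^\ell\in\cX_0$, and $\cN(\bxi^\ell)$ has moments of all orders. In probability in $\cX$,
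$$
\lim_{\e\to0}J(\xi^{\ell,\e},c_\e)=\bxi^\ell\quad(\ell<\infty),\qquad\lim_{\ell\to\infty}\bxi^\ell=\bxi\equiv\bxi^\infty .
$$
\end{lemma}
\begin{proof}
Let $F$ be a stationary field in the chaos of order $m\leq2$, with frequencies $O(2^j)$. By the Sobolev inequality, the $L^q(\PP)$ norm of $\sup_{[n,n+1]}|F|$ is at most $C2^{j/q}q^{m/2}\|F(0)\|_{L^2(\PP)}$. Tchebishev's inequality and a union bound over $n$ give
\begin{equation}\label{sup}
\big\|\sup_x\Lambda^{-3m/4}|F|\big\|_{L^p(\PP)}\leq C_p(1+j)\|F(0)\|_{L^2(\PP)}.
\end{equation}
Let $u$ be $\xi^{\ell,\e}$ or $\xi$, and set $Q_n\equiv w\circ\Delta_nu-\E(w\circ\Delta_nu)$. Uniformly in $\ell$ and $\e$, we have $\E|\Delta_nu(0)|^2\leq C2^n$. The quadratic form $\Delta_jQ_n$ has a symbol of size $2^{-n}$, supported where $|\eta_1|+|\eta_2|\leq C2^n$ and $|\eta_1+\eta_2|\leq2^{j+1}$. Hence $\E|\Delta_jQ_n(0)|^2\leq C2^{j-n}$, and $\Delta_jQ_n=0$ for $j>n+6$. By (\ref{sup}),
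\begin{equation}\label{blocks}
\big\|\,\|(\Delta_nu,Q_n)\|_{\cX}\big\|_{L^p(\PP)}\leq C_p2^{-3\delta n/4}.
\end{equation}
The mean $\E(w\circ\Delta_nu)$ is a Riemann sum of step $1/\ell$. If $\chi_n$ is the symbol of $\Delta_n$, then
$$
\E(w\circ\Delta_nu)=-\frac1{2\pi}\int_0^\infty\frac{(1-\chi(\eta))\chi_n(\eta)}{\eta(1+\e\eta)}d\eta+\rho_n(\ell,\e),\qquad|\rho_n|\leq\frac{C}{2^n\ell}.
$$
For $\e=0$ and $n\geq1$ we get $w\circ S_nu+\alpha_n=\alpha_0+\sum_{j\leq n}(Q_j+\rho_j)$. The limit as $n\to\infty$ defines the second component of $\bxi^\ell$, and (\ref{blocks}) bounds $\cN(\bxi^\ell)$. For $\e>0$ we get
$$
w\circ u+c_\e=\alpha_0+o(1)+\sum_j(Q_j+\rho_j)\qquad(\e\to0).
$$
As $\e\to0$, or as $\ell\to\infty$ with $\e=0$, each $(\Delta_nu,Q_n)$ converges in $L^2(\PP)$ at every point $x$. By (\ref{sup}) and the Bernstein inequality, it converges in probability for $\|\cdot\|_{\cX}$. Together with (\ref{blocks}), this gives the two limits. In particular $\bxi^\ell\in\cX$. Its law is translation invariant, so $\bxi^\ell\in\cX_r$ by Proposition~\ref{sa}.
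\end{proof}

Until the end of Proposition~\ref{per}, we fix $\ell<\infty$ and $t>0$, and the constants may depend on them. Negative times are treated in the same way. Let $P_N$ be the projector on the modes $e^{inx/\ell}$, $|n|\leq N$. For $0<\e<1/2$, let $u_N$ solve
\begin{equation}\label{BON}
\partial_tu_N+\partial_x\big(|D|u_N+P_N(u_N^2)\big)=0,\qquad u_N(0)=P_N\xi^{\ell,\e}.
\end{equation}
This ODE conserves the Lebesgue measure, $\int u^2$ and $\int(\frac12u|D|u+\frac13u^3)$; see \cite[Section~1]{Tz1}. Hence the law of $u_N(0)$, multiplied by $e^{-V}$, is invariant, where
$$
V(u)\equiv\frac\e3\int_{\T_\ell}u^3 .
$$
This measure need not be finite. We will use it only where $|V|\leq M\equiv\log(1/\e)$.

\begin{lemma}\label{cubic}
Let $u=P_N\xi^{\ell,\e}$ and $K\geq1$. Uniformly in $N$ and $\e$,
\begin{gather}
\E|V(u)-V(P_Ku)|^2\leq C(\e K)^{-1/3},\qquad\E|V(u)-V(u-P_Ku)|^2\leq C\e K,\label{c1}\\
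\PP(|V(u)|\geq\lambda)\leq Ce^{-c\lambda^2}\qquad(0\leq\lambda\leq M).\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
Set $a_n=(1+\e|n|/\ell)^{-1}$, so that $\|a\|_{l^r}\leq C\e^{-1/r}$ for $r>1$. As in \cite{Tz1}, $V(u)$ belongs to the third chaos because $u$ has zero mean. By orthogonality and Young's inequality,
$$
\E V^2\leq C\e^2\sum_{n_1+n_2+n_3=0}a_{n_1}a_{n_2}a_{n_3}\leq C\e^2\|a\|_{l^{3/2}}^3\leq C .
$$
For (\ref{c1}) we restrict the sum to $|n_1|>K$ or to $|n_1|\leq K$. In the first case we use $\|a\one_{|n|>K}\|_{l^{3/2}}\leq C\e^{-1}K^{-1/3}$. In the second case the sum is at most $CK\|a\|_{l^2}^2$.

Now regard $V$ as a function of the underlying standard Gaussian vector. Then $\E|\nabla V|^2=3\E V^2\leq C$. By Wick's formula,
$$
\E\,{\rm tr}(\nabla^2V)^4\leq C\e^4\sum_na_n^2\big((a*a)_n\big)^2\leq C\e^4\|a\|_{l^2}^6\leq C\e .
$$
Here the crossing pairing is the sum of $a_{n_1}a_{n_2}a_{n_3}a_{n_4}a_{n_1-n_2}a_{n_2-n_3}$ over $n_1+n_3=n_2+n_4$. It is reduced to the displayed sum by $2a_{n_2}a_{n_4}\leq a_{n_2}^2+a_{n_4}^2$. Thus the operator norm of $\nabla^2V$ is $O(\sqrt p\,\e^{1/4})$ in $L^p(\PP)$.

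We apply the Maurey-Pisier inequality $\|F-\E F\|_{L^p}\leq C\sqrt p\,\|\nabla F\|_{L^p}$ (see \cite{Pi}) to $|\nabla V|$ and then to $V$. We get $\|V\|_{L^p}\leq C\sqrt p\,(1+p\e^{1/4})$. Tchebishev's inequality, with $p$ a small multiple of $\lambda^2$, gives (\ref{c2}).
\end{proof}

Let $\Omega_\sigma$ be the event that $|V(u_N)|\leq M$ on $[0,\sigma]$, and set $G\equiv\one_{\Omega_0}e^{-V(u_N(0))}$. By (\ref{c2}), $\E G^2\leq C$. By the invariance, for $F\geq0$ and $0\leq\sigma'\leq\sigma$,
\begin{align}
\E\big(\one_{\Omega_\sigma}G\,F(u_N(\sigma'))\big)&\leq\E\big(G\,F(u_N(0))\big),\label{i1}\\
\E\big(\one_{\Omega_\sigma}F(u_N(\sigma'))\big)&\leq\e^{-2}\,\E F(u_N(0)).\label{i2}
\end{align}

\begin{lemma}\label{stop}
We have $\PP(\Omega_t)\to1$ as $\e\to0$, uniformly in $N$.
\end{lemma}
\begin{proof}
Write $V_\sigma=V(u_N(\sigma))$. For $u=u_N(0)$, the Fourier coefficients of nonzero index of $u^2$ and $(P_Ku)^2$ are $O(\e^{-1/2})$ in every $L^p(\PP)$. Hence the derivative of $V(P_Ku)$ along (\ref{BON}) is $O(K^3)$ in $L^p(\PP)$. Let $\sigma'<\sigma\leq t$ and $h=\sigma-\sigma'$. By (\ref{c1}) and (\ref{i2}), with $K$ comparable to $h^{-3/10}$,
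$$
\|\one_{\Omega_\sigma}(V_\sigma-V_{\sigma'})\|_{L^{40}(\PP)}\leq C\e^{-1}(K^{-1/6}+hK^3)\leq C\e^{-1}h^{1/20}.
$$
Let $I_j$ be the maximum of $\one_{\Omega_\sigma}|V_\sigma-V_{\sigma'}|$ over consecutive points $\sigma'<\sigma$ of the grid $[0,t]\cap t2^{-j}\Z$. Then $\E I_j\leq C\e^{-1}2^{-j/40}$. Choose $2^{j_0}$ comparable to $\e^{-80}$, so that $\E\sum_{j>j_0}I_j\leq C\e$.

Let $I$ be the maximum of $\one_{\Omega_\sigma}|V_\sigma|$ over the grid of index $j_0$. By (\ref{c2}) and (\ref{i2}), $\PP(I\geq M/2)\leq C\e^{-82}e^{-cM^2/4}$, which tends to $0$.

On $\Omega_0\setminus\Omega_t$, consider the first time at which $|V_\sigma|=M$, and approach it from the left by grid points. This gives $M\leq I+\sum_{j>j_0}I_j$, an event whose probability tends to $0$. Finally $\PP(\Omega_0)\to1$ by (\ref{c2}).
\end{proof}

We next remove the truncation. At a fixed temperature this was done by Deng \cite{De}. We give a short spectral proof, valid for every $\e$. A related strategy is used for NLS in \cite{Dey}.

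\begin{lemma}\label{gal}
For fixed $\e$, $\one_{\Omega_t}\|u_N(t)-u^{\ell,\e}(t)\|_{H^{-\delta}}\to0$ in probability as $N\to\infty$.
\end{lemma}
\begin{proof}
By scaling we work on $\T_1$. In this proof $\Pi$, $L=D+T_u$ and the norms refer to the circle. We use the following results of \cite{GK} and \cite[Theorem~6 and Section~3]{GKT}, which are stated there for the unknown $-u(-t)$.

Let $u\in H^{-\delta}$ be real with zero mean. The spectrum of $L$ on the Hardy space consists of simple eigenvalues with $\lambda_{j}\geq\lambda_{j-1}+1$. The unit eigenfunctions can be normalized by $\la f_0,1\ra>0$ and $\la f_j,e^{ix}f_{j-1}\ra>0$. Then $\lambda_j$ and $f_j$ depend continuously on $u$. The numbers $\lambda_j$ and $z_j\equiv\la1,f_j\ra$, $j\geq0$, determine $u$. Along (\ref{BO}) the $\lambda_j$ are constant and $\dot z_j=-i\omega_jz_j$, where $\omega_j=\sum_{k<j}(2\lambda_k+1)$.

Set
$$
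\mathcal E_N\equiv\int_0^t\|u_N\|_{L^4}^2\Big(N^{-1/5}(1+\|u_N\|)+\|(1-P_{N-2\sqrt N})u_N\|\Big)d\sigma .
$$
We first prove a deterministic claim. {\it Suppose that, along a sequence $N\to\infty$, solutions of the truncated equation converge to $u$ in $C([0,t];H^{-\delta})$ and $\mathcal E_N\to0$. Then $u$ is the solution of (\ref{BO}) with datum $u(0)$.}

The function $u_N$ solves (\ref{BO}) with the source term $e=\partial_x(1-P_N)(u_N^2)$. Let $R_j$ be the reduced resolvent of $L$ at $\lambda_j$; its norm is at most $1$. The derivatives of $\lambda_j$ and $f_j$ in the direction $e$ are $\la ef_j,f_j\ra$ and $-R_j\Pi(ef_j)+i\vartheta_jf_j$, with $\vartheta_j\in\R$. The normalization gives $\vartheta_0\la f_0,1\ra={\rm Im}\la ef_0,R_01\ra$ and
$$
(\vartheta_j-\vartheta_{j-1})\la f_j,e^{ix}f_{j-1}\ra={\rm Im}\la ef_j,R_j(e^{ix}f_{j-1})\ra-{\rm Im}\la ef_{j-1},R_{j-1}\Pi(e^{-ix}f_j)\ra .
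$$
All the trajectories stay in a compact subset of $H^{-\delta}$. On this set the normalizing scalar products are bounded from below. Also $\|f\|_{H^{1-\delta}}\leq C(\|f\|+\|Lf\|)$ there, because $\|uf\|_{H^{-\delta}}\leq C\|u\|_{H^{-\delta}}\|f\|_{H^{3/4}}$. So, for fixed $j$, both $|\dot\lambda_j|$ and $|\dot z_j+i\omega_jz_j|$ are bounded along $u_N$ by finitely many terms $C|\la ef,h\ra|$, where $f,Lf,h,Lh$ are bounded in $H^{1-\delta}$.

Now
$$
|\la ef,h\ra|\leq C\|u_N\|_{L^4}^2\|(1-P_N)D(f\bar h)\| .
$$
By symmetry we consider only $(Df)\bar h=(Lf)\bar h-\Pi(u_Nf)\bar h$. The first term is bounded in $H^{1-\delta}$, so it contributes $O(N^{\delta-1})$. In the second term we replace $f,h$ by $P_{\sqrt N}f,P_{\sqrt N}h$. By the Sobolev inequality this costs $CN^{-1/5}\|u_N\|$. After that, only the modes $|n|>N-2\sqrt N$ of $u_N$ survive the projector $1-P_N$. Hence $\int_0^t|\la ef,h\ra|\leq C\mathcal E_N$. In the limit, $\lambda_j$ and $z_j$ evolve along $u$ as they do along (\ref{BO}), and the claim follows.

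We return to the random solutions. At time zero, in every $L^p(\PP)$, $\|u_N\|_{L^4}$ is $O_\e(\sqrt{\log N})$ and $\|(1-P_{N-2\sqrt N})u_N\|$ is $O_\e(N^{-1/4})$. By (\ref{i2}), $\E(\one_{\Omega_t}\mathcal E_N)\leq C_\e N^{-1/6}$. As in \cite{BTT}, (\ref{i2}) also bounds the expected norm of $\one_{\Omega_t}u_N$ in
$$
L^p([0,t];H^{-\delta/4})\cap W^{1,p}([0,t];H^{-3}).
$$
For large $p$ this space embeds compactly in $C([0,t];H^{-\delta})$. Thus on $\Omega_t$, outside an event of arbitrarily small probability and for $N$ large, $u_N$ lies in a fixed compact set and $\mathcal E_N\leq N^{-1/10}$. By the claim and a contradiction argument, $u_N(t)$ is then uniformly close to the solution of (\ref{BO}) with datum $u_N(0)$. The latter tends to $u^{\ell,\e}(t)$ by the continuity of the flow.
\end{proof}

\begin{proposition}\label{per}
Almost surely $\Phi(t)\bxi^\ell$ is defined. It has the law of $\bxi^\ell$, and it is the limit in probability of $\bv_\e\equiv J(\tau_{2c_\e t}u^{\ell,\e}(t),c_\e)$ as $\e\to0$.
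\end{proposition}
\begin{proof}
Let $\e$ run along a sequence tending to $0$, and set $\bu_\e\equiv J(\xi^{\ell,\e},c_\e)$. By Lemma~\ref{smooth} and the well-posedness in $H^{-\delta}$, we have $(\bu_\e,\bv_\e)\in\overline\Gamma_t$. Define $\tilde\bu_\e,\tilde\bv_\e$ in the same way from $u_N$. By Lemmas~\ref{stop} and \ref{gal}, we can choose $N=N(\e)$ so that $\tilde\bu_\e-\bu_\e$ and $\tilde\bv_\e-\bv_\e$ tend to $0$ in probability. Write $G_\e$ for the corresponding $G$. By (\ref{i1}) and translation invariance, for Borel $F:\cX\to[0,1]$,
\begin{equation}\label{key}
\E\big(\one_{\Omega_t}G_\e F(\tilde\bv_\e)\big)\leq\E\big(G_\e F(\tilde\bu_\e)\big).
\end{equation}
Using (\ref{c2}) and the Cauchy-Schwarz inequality, we deduce that for $0\le A\leq M$,
$$
\E F(\tilde\bv_\e)\leq1-\PP(\Omega_t)+Ce^{-cA^2}+Ce^A\big(\E F(\tilde\bu_\e)\big)^{1/2}.
$$
Since $\tilde\bu_\e\to\bxi^\ell$, the sequence $(\tilde\bv_\e)$ is tight. Its limit laws are absolutely continuous with respect to the law of $\bxi^\ell$, hence carried by $\cX_0$. The same is then true for $(\bv_\e)$, and Corollary~\ref{conv} gives the convergence.

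To identify the law, let $G_0$ be a weak limit point of $G_\e$ in $L^2(\PP)$. By (\ref{c2}), $\E G_0>0$. For $A,K\geq1$, the bound $\E G_\e^2\leq C$ and (\ref{c1}) give
$$
\limsup_{\e\to0}\E\Big|G_\e-\min\big(A,e^{-V((1-P_K)u_N(0))}\big)\Big|\leq\frac CA .
$$
Therefore $G_0$ is a function of $(g_n)_{n>K}$ for every $K$. By the zero-one law it is constant. Passing to the limit in (\ref{key}), we obtain $\E F(\Phi(t)\bxi^\ell)\leq\E F(\bxi^\ell)$ for continuous $F$. Replacing $F$ by $1-F$ gives the equality.
\end{proof}

We can now let $\ell\to\infty$. The pairs $(\bxi^\ell,\Phi(t)\bxi^\ell)$ belong to $\Gamma_t$. By Lemma~\ref{lift} and Proposition~\ref{per}, the first component tends to $\bxi$ in probability and the second one tends to $\bxi$ in law. By Corollary~\ref{conv}, $\Phi(t)\bxi$ is almost surely defined and is the limit of $\Phi(t)\bxi^\ell$ in probability. In particular it has the law of $\bxi$. This proves (i) and the invariance of $\mu$. The other assertions of (ii) follow from the invariance and the remarks preceding Corollary~\ref{conv}.

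For (iii), let $\zeta\in C_0^\infty(\R)$ and $|t-t'|\leq1$. By Proposition~\ref{stab}, the invariance and Lemma~\ref{lift}, there is $K$ such that $\|\zeta(\Phi(t)\xi-\Phi(t')\xi)\|_{H^{-K}}$ is $O(|t-t'|^\theta)$ in every $L^p(\PP)$. We interpolate with the bound in $H^{-\frac12-2\delta}$. This gives the same estimate in $H^s$, with a smaller $\theta>0$ independent of $p$. Kolmogorov's continuity criterion completes the proof of Theorem~\ref{thm1}. \qed

\section{Proof of Theorem~\ref{thm2}}

For a real $h\in C_0^\infty(\R)$ and $\bu=(u,Z)\in\cX$, we set
$$
\bu+h\equiv\big(u+h,\ Z+w(h)\circ(u+h)+w(u)\circ h\big).
$$
This operation is continuous in $\bu$ and sends $J(u,c)$ to $J(u+h,c)$. It changes $w_k$ by $O(2^{-k})$ and $Z_n$ by $O(2^{-n})$ in $\|\cdot\|_*$. By (\ref{p3}), $L_{\bu+h}=L_\bu+T_h$, with the same domain. It follows that $\cX_0+h=\cX_0$.

The following statement is a local form of the Galilean invariance.

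\begin{lemma}\label{galileo}
Let $T_n\to\infty$, $0\leq t_n\leq T_n$, $t_n/T_n\to\sigma$ and $a>0$. Let $h_n\in C_0^\infty(\R)$ satisfy $0\leq h_n\leq a/(2T_n)$, and $h_n(x)=a/(2T_n)$ for $|x|\leq T_n^{3/2}$. Suppose that $\bv_n=\Phi(t_n)\bu_n$ and $\bv_n'=\Phi(t_n)(\bu_n+h_n)$ stay in a compact subset of $\cX_0$. Then $\|\bv_n'-\tau_{a\sigma}\bv_n\|_{\cX}\to0$.
\end{lemma}
\begin{proof}
We may suppose that $\bv_n\to\bv$ and $\bv_n'\to\bv'$ in $\cX_0$. Let $U_n$ and $U_n'$ be the unitary operators of the two evolutions. Set $a_n=at_n/T_n$ and $W_n=\tau_{-a_n}U_n'U_n^*$. Then
$$
L_{\tau_{-a_n}\bv_n'}W_n-W_nL_{\bv_n}=\tau_{-a_n}U_n'T_{h_n}U_n^*,
$$
and this operator has norm $O(1/T_n)$. For $f\in\cD_{\bv_n}$, two applications of (\ref{rel}) give
$$
XW_nf-W_nXf=\tau_{-a_n}U_n'\,\Pi\big((2t_nh_n-a_n)U_n^*f\big).
$$
We have $|2t_nh_n(x)-a_n|\leq aT_n^{-3/2}|x|$. So the norm of the right hand side is at most
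$$
aT_n^{-3/2}\|XU_n^*f\|=aT_n^{-3/2}\|(X-2t_nL_{\bv_n})f\|\leq CT_n^{-1/2}\big(\|Xf\|+\|f\|_{\bv_n}\big).
$$
By Lemma~\ref{closed}, $(\bv,\tau_{-a\sigma}\bv')\in\Gamma_0$. Proposition~\ref{stab} then gives $\bv'=\tau_{a\sigma}\bv$.
\end{proof}

We prove Theorem~\ref{thm2} by induction on $k$, the case $k=1$ being the invariance. By approximation in $L^1(d\mu)$, we may suppose that each $F_j$ is a real bounded Lipschitz function of finitely many $\la u,\varphi\ra$, $\varphi\in C_0^\infty(\R)$. Translations are mixing of all orders, since the restrictions of $\xi$ to disjoint intervals are independent.

Consider a sequence of configurations $(t_j,x_j)$ as in the statement, whose index we omit. It suffices to prove the convergence along a subsequence. After relabeling and using the invariance, we may suppose that $0=t_1\leq\dots\leq t_k=T$.

{\bf Case 1: $T$ is bounded.} We may suppose that each $t_j$ converges. By Theorem~\ref{thm1}, $F_j\circ\Phi(t_j)$ then converges in $L^1(d\mu)$. Since $|x_i-x_j|\to\infty$ for $i\neq j$, the result follows from the mixing of translations.

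{\bf Case 2: $T\to\infty$.} We may suppose that $t_j/T\to\sigma_j$, so that $\sigma_1=0$ and $\sigma_k=1$. By the induction hypothesis, we may also suppose that $\int F_kd\mu=0$. Set $v_j\equiv\tau_{x_j}\Phi(t_j)\xi$. We must show that $I\equiv\E\prod_jF_j(v_j)$ tends to $0$.

Fix $a>0$. Choose $h\in C_0^\infty(\R)$ with $0\leq h\leq a/(2T)$, equal to $a/(2T)$ on each interval $|x+x_j|\leq T^{3/2}$, and with a support of measure $O(T^{3/2})$. Then
$$
\|h\|^2\leq CT^{-1/2}.
$$
By the Cameron-Martin theorem, the total variation distance between the laws of $\xi+h$ and $\xi$ tends to $0$. So $I$ changes by $o(1)$ if each $v_j$ is replaced by $v_j'\equiv\tau_{x_j}\Phi(t_j)(\xi+h)$.

The law of $v_j$ is $\mu$, and that of $v_j'$ tends to $\mu$ in total variation. By inner regularity, the corresponding pairs lie in a fixed compact subset of $\cX_0$ with probability arbitrarily close to $1$. We apply Lemma~\ref{galileo} to the datum $\tau_{x_j}\bxi$ and the perturbation $\tau_{x_j}h$. As the lemma holds for arbitrary sequences of data, its conclusion is uniform on this event. Hence $F_j(v_j')-F_j(\tau_{a\sigma_j}v_j)\to0$ in probability, and
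$$
I=\E\Big(F_1(v_1)\prod_{j=2}^kF_j(\tau_{a\sigma_j}v_j)\Big)+o(1).
$$
As in \cite{Ma}, we average over $a=1,\dots,A$ and use the Cauchy-Schwarz inequality to remove $F_1$. The induction hypothesis, applied to $v_2,\dots,v_k$, gives
$$
\limsup|I|^2\leq\frac{\|F_1\|_{L^\infty}^2}{A^2}\sum_{a,b=1}^A\ \prod_{j=2}^k\int\big(F_j\circ\tau_{(a-b)\sigma_j}\big)F_j\,d\mu .
$$
All the factors are bounded. Since $\sigma_k=1$ and $\int F_kd\mu=0$, the factor $j=k$ tends to $0$ as $|a-b|\to\infty$. The right hand side therefore tends to $0$ as $A\to\infty$, and Theorem~\ref{thm2} is proved. \qed

\end{document}
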